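\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,algorithm,algorithmic}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{observation}{Observation}

\newcommand{\Poly}{\mathcal{P}}

\title{Computing shortest monotone paths and edit distance\\ using few variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that finds an exact shortest path in a plane graph whose $n$ edges all point from left to right. The input resides in read-only memory, weights have $O(\log n)$ bits, and the algorithm uses $2^{O(\sqrt{\log\log n})}$ variables, that is, $(\log n)^{1+o(1)}$ bits. The same workspace suffices for the edit distance and a longest common subsequence of two strings. Up to any inverse-polynomial error, it also suffices for a shortest monotone path in a polygon with holes and for the dynamic time warping distance of two polygonal chains. To our knowledge, the best previous bound for each of these problems was the $O(\log^2 n)$ bits given by Savitch's recursion of 1970. All the results follow from one theorem: iterated $(\min,+)$ products of Monge matrices can be computed in almost logarithmic space.
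\end{abstract}

\section{Introduction}

A path in the plane is \emph{monotone} if its $x$-coordinate never decreases. Monotone paths among obstacles are a classical subject in computational geometry~\cite{acm,lp}. Finding a shortest one is also the task behind the standard ways of comparing two sequences: edit distance, longest common subsequence and dynamic time warping all ask for an optimal monotone path in a weighted grid. Dynamic programming solves these problems in polynomial time~\cite{wf}, and for sequences a linear number of variables is enough~\cite{hirschberg}.

We ask how small the workspace can be when the input may be read freely but not modified. Inside a simple polygon very little is needed. Barba, Korman, Langerman and Silveira~\cite{bkls} computed the visibility polygon of a point with a constant number of variables, and showed how additional variables speed up the computation. Asano, Mulzer and Wang~\cite{amw} found shortest paths with a constant number of variables, and Har-Peled~\cite{hp} gave a time-space trade-off. These algorithms rely on the absence of holes. With holes there can be exponentially many locally shortest routes, even monotone ones. Shortest paths in this setting appear as Open Problem~3 in the survey of Banyassady, Korman and Mulzer~\cite{survey}.

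The general tool available is Savitch's recursion~\cite{savitch}, which tries every vertex as the midpoint of the path and recurses on both halves. It uses $O(\log n)$ variables, or $O(\log^2 n)$ bits. This is still the bound quoted for edit distance and longest common subsequence in the recent work of Chmel \emph{et al.}~\cite{cdkmr}. If polynomial time is required, Kiyomi \emph{et al.}~\cite{kho} achieve slightly sublinear space for the latter problem.

More is known about the mere existence of a path. Allender \emph{et al.}~\cite{abcdr} placed reachability in layered grid graphs in unambiguous logarithmic space. Chakraborty and Tewari~\cite{ct} decided reachability in layered planar graphs in polynomial time and $O(n^\varepsilon)$ space. Stolee and Vinodchandran~\cite{sv} used $O(\log n+\log^2 k)$ bits for planar acyclic graphs with $k$ sources. None of these algorithms computes distances.

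\subsubsection*{Results}

We reduce the workspace for shortest monotone paths from $O(\log^2 n)$ bits to
\[
\log n\cdot 2^{O(\sqrt{\log\log n})}=(\log n)^{1+o(1)}
\]
bits. The only geometric fact we use is that two crossing paths can exchange their tails. Accordingly, the main result (Theorem~\ref{thm:main}) holds for every layered graph whose costs satisfy the Monge inequality.

Such a graph has three parameters: the number of layers, the size of a layer, and the precision of the costs. We divide the logarithms of all three by about $r$, at the price of a factor $O(r)$ in space, and then recurse.

Section~\ref{sec:prelim} contains the definitions. Section~\ref{sec:structure} deals with the size of the layers. It shows that a cheap path can be rerouted so that it moves from one narrow part of the graph to another only at a few computable vertices. Section~\ref{sec:refine} uses this to improve a distance estimate by solving an instance that is small in all three respects. Section~\ref{sec:dc} schedules the improvements so that the numbers of rounds needed for the three parameters are added rather than multiplied. It ends with the applications (Theorem~\ref{thm:summary}).

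Several ingredients are borrowed. Apostolico \emph{et al.}~\cite{aalm} used products of Monge matrices for string editing. The exchange of tails is an instance of submodularity on a lattice~\cite{topkis}. Reweighting by coarse distances is the scaling technique of Gabow~\cite{gabow}. Our schedule is inspired by cascading divide-and-conquer~\cite{cole,acg}. Saving space by performing many doublings per level of recursion goes back to~\cite{nsw,sz}. The proofs below are self-contained.

\medskip
{\bf Remark:} our results concern space. The resulting time bound is $n^{(\log n)^{o(1)}}$, which improves on Savitch's $n^{O(\log n)}$ but is not polynomial. For a geodesic that consists of $k$ monotone parts we need $O(\log k)$ further variables. Thus we do not improve the worst case for unrestricted paths among holes.

\section{Preliminaries}\label{sec:prelim}

\subsubsection*{Model and precision}

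The input is read-only and the output is write-only. Everything else, including the recursion stack, is workspace. A variable holds $O(\log n)$ bits. Since our subproblems have much shorter addresses than the input, we measure workspace in bits. In the applications, coordinates and weights are integers of $O(\log n)$ bits. Euclidean lengths are computed up to an additive error $n^{-a}$, for any fixed $a$.

Intermediate results need not be stored, because each of their bits can be recomputed when it is requested. This gives the standard composition rule (see~\cite{ab}).

\begin{observation}\label{obs:compose}
Consider $t$ deterministic procedures, each of which reads the input and the outputs of earlier ones. Suppose that each uses at most $s$ bits and that the input and all outputs have total length at most $2^s$. Then the last output can be produced with $O(ts)$ bits.
\end{observation}

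\subsubsection*{Definitions and basic properties}

A \emph{Monge graph} of \emph{length} $m$ and \emph{width} $N$ has disjoint layers $V_0,\dots,V_m$, each a copy of $\{1,\dots,N\}$. Every pair $(x,y)\in V_{j-1}\times V_j$ is an edge, with a cost $c(x,y)\in[0,\infty]$. We require that
\begin{equation}\label{eq:monge}
c(x,y)+c(x',y')\le c(x,y')+c(x',y)\qquad\text{whenever } x\le x' \text{ and } y\le y'.
\end{equation}
A layer with fewer than $N$ vertices is padded with vertices whose edges all cost $\infty$. This preserves~\eqref{eq:monge}.

A \emph{path} $P=(P_i,\dots,P_j)$, with $i<j$, has one vertex in each of the layers $V_i,\dots,V_j$. Its cost $c(P)$ is the sum of the costs of its edges. The pair $(P_i,P_j)$ has \emph{span} $j-i$. A \emph{region} is a set $R$ of vertices. We write $R_j=R\cap V_j$ and call $\max_j|R_j|$ the width of $R$. A path goes \emph{through} $R$ if all its vertices, except possibly its two ends, lie in $R$. Let $d_R(u,v)$ be the least cost of a path from $u$ to $v$ through $R$, or $\infty$ if there is none. We omit the subscript when $R$ contains all vertices.

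For paths $P,Q$ on the same layers, let $P\wedge Q$ and $P\vee Q$ be their layerwise minimum and maximum. Summing~\eqref{eq:monge} along the paths gives the following.

\begin{observation}\label{obs:uncross}
We have $c(P\wedge Q)+c(P\vee Q)\le c(P)+c(Q)$. If $P$ and $Q$ go through $R$, then so do $P\wedge Q$ and $P\vee Q$. Consequently, $d_R$ satisfies~\eqref{eq:monge} on $V_i\times V_j$ for all $i<j$.
\end{observation}

Our subroutines only see approximate costs. Write $[z]_D=\min(z,D)$. An \emph{$(\eta,D)$-estimate} of $z\in[0,\infty]$ is an integer $\tilde z\in[0,D]$ with $|\tilde z-[z]_D|\le\eta$. If $D'\le D$, then $[\tilde z]_{D'}$ is an $(\eta,D')$-estimate. The estimates need not satisfy~\eqref{eq:monge}; we only ever apply that inequality to true costs.

\begin{observation}\label{obs:estimate}
Let $\tilde z$ be an $(\eta,D)$-estimate of $z$. If $z\le D$ or $\tilde z<D-\eta$, then $|\tilde z-z|\le\eta$.
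\end{observation}

\section{Understanding cheap paths}\label{sec:structure}

In this section and the next we fix the following data:
\begin{itemize}
\item[-] a Monge graph of width $N$ and length at most $m$;
\item[-] integers $D\ge2$ and $M\ge\max(64m^2,8D)$;
\item[-] a given set of \emph{cheap} edges, which contains every edge of cost at most $D$ and no edge of cost more than $2D$;
\item[-] a region $R$ of width at most $M^h$, where $h\ge1$ is an integer.
\end{itemize}
We first construct narrower regions by following the highest and the lowest cheap edges.

A \emph{cut} of a layer is a number in $\{0,\dots,N\}$. Let $C_j$ consist of $0$, $N$ and every $M^{h-1}$-th vertex of $R_j$, so that $|C_j|\le M+2$. For a cut $\gamma$ of $V_{j-1}$, put
\[
f_j(\gamma)=\max\{y\in V_j:\ (x,y)\text{ is cheap for some }x\le\gamma\},
\]
where the maximum of the empty set is $0$. The function $f_j$ is nondecreasing. The \emph{upper cuts} are defined by
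\[
\Gamma_0=C_0,\qquad \Gamma_j=C_j\cup f_j(\Gamma_{j-1}).
\]
Over all layers there are at most $(m+1)^2(M+2)\le M^2/8$ of them. For each $\gamma\in\Gamma_{j-1}$ with $f_j(\gamma)>0$, the \emph{witness} of $\gamma$ is the cheap edge $(x_0,f_j(\gamma))$ with the smallest $x_0$. Note that $x_0\le\gamma$.

An \emph{upper block} is an interval $(\gamma,\gamma']$ between consecutive upper cuts of a layer. An upper block $(\gamma,\gamma']$ of $V_{j-1}$ is the \emph{parent} of all upper blocks of $V_j$ contained in $(f_j(\gamma),f_j(\gamma')]$. These intervals are disjoint, so a block has at most one parent. An \emph{upper track} is the union of an upper block and all its ancestors.

Consider a cheap edge $(x,y)\in V_{j-1}\times V_j$ with $x$ in the upper block $(\gamma,\gamma']$. We have $y\le f_j(\gamma')$. If $y>f_j(\gamma)$, then the block of $x$ is the parent of the block of $y$. Otherwise we call the edge a \emph{drop}, and assign to it the witness of $\gamma$.

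Reversing the order of every layer preserves~\eqref{eq:monge}. The same construction in the reversed order defines \emph{lower blocks}, \emph{lower tracks}, their witnesses, and the counterpart of a drop, which we call a \emph{rise}. An edge can be both a rise and a drop. The definitions give the next observation; for its first claim, recall that $f_j(\gamma)$ is itself an upper cut.

\begin{observation}\label{obs:witness}
If $(x,y)$ is a drop with witness $(x_0,y_0)$, then every vertex in the upper block of $x$ is at least $x_0$, and every vertex in the upper block of $y$ is at most $y_0$. A path of cheap edges without drops is contained in the upper track that ends at the block of its last vertex. The same holds for rises, lower blocks and lower tracks, with the inequalities reversed.
\end{observation}

The \emph{pieces} of $R$ are the regions $R\cap A$, $R\cap B$ and $R\cap A\cap B$, where $A$ is an upper track and $B$ is a lower track.

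\begin{observation}\label{obs:pieces}
There are at most $M^4$ pieces, each of width at most $M^{h-1}$. The pieces and the witnesses can be listed with $O(\log(NM))$ bits.
\end{observation}

Indeed, a track meets each layer in at most one block, and a block contains at most $M^{h-1}$ vertices of $R$. To list the upper cuts, we start from each element of each $C_j$ and apply $f_{j+1},f_{j+2},\dots$, keeping only the current value. Tracks are listed by following parents.

Now fix $u\in V_i$ and $v\in V_j$ with $i<j$, and an integer $\eta\ge1$ with $4m\eta\le D$. Suppose that we are given an $(\eta,8D)$-estimate $T_X(x,y)$ of $d_X(x,y)$ for every piece $X$ and every pair $(x,y)$ of positive span within the layers $V_i,\dots,V_j$.

The \emph{anchors} are $u$, $v$ and the endpoints of witnesses that lie in these layers. There are at most $M^2$ anchors. Take a piece $X$ and a pair of anchors $(p,q)$ of span at least two, with $p\in V_{a-1}$. For $y\in X_a$ define
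\begin{equation}\label{eq:phi}
\phi(y)=c(p,y)+d_X(y,q),\qquad \tilde\phi(y)=T_X(p,y)+T_X(y,q).
\end{equation}
For each value attained by $\tilde\phi$, select the lowest and the highest vertex of $X_a$ attaining it. The \emph{landmarks} are $u$, $v$ and the vertices selected for all choices of $X,p,q$. Since $\tilde\phi$ takes at most $16D+1\le 2M+1$ values, there are at most $2+2M^8(2M+1)\le M^{10}$ landmarks.

The following lemma is the heart of the paper.

\begin{lemma}\label{lem:key}
If $d_R(u,v)\le D$, then there is a path from $u$ to $v$ through $R$, of cost at most $d_R(u,v)+4m\eta$, that is a concatenation of subpaths each of which joins two landmarks through a single piece.
\end{lemma}
\begin{proof}
The claim is trivial if $j=i+1$, so assume that $j\ge i+2$. Let $P$ be an optimal path through $R$. All its edges are cheap. Mark each drop of $P$ as a drop and each rise as a rise. In addition, give both marks to the first edge and to the last edge.

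Removing the marked edges splits the inner vertices of $P$ into \emph{stretches}. Each stretch is entered and left by a marked edge. A stretch is a \emph{turn} if it is entered by an edge marked as a rise and left by one marked as a drop, or vice versa. The first and last stretches are turns. If a stretch is not a turn, then its two bounding edges carry one mark each, and it is the same mark.

We reroute the turns one at a time so that each starts at a landmark. Every rerouting will increase the cost by at most $4\eta$, so that $c(P)\le D+4m\eta\le 2D$ throughout. It will change only vertices of that turn, and it will keep each of them in $R$, in its upper block and in its lower block. We retain the original marks and witnesses. The inequalities of Observation~\ref{obs:witness} remain true, because they depend only on the blocks.

Let $P_a,\dots,P_e$ be a turn. By symmetry, assume that it is entered by a rise and left by a drop. It originally contained neither rises nor drops, so it lies in an upper track $A$ and in a lower track $B$. Let $X=R\cap A\cap B$. In each of the layers $V_a,\dots,V_e$, this piece consists of the vertices of $R$ that share both blocks with the vertex of $P$.

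We claim that there are anchors $p\in V_{a-1}$ and $q\in V_{e+1}$ with
\begin{equation}\label{eq:anchors}
\begin{aligned}
p&\ge P_{a-1}, &\qquad c(p,P_a)&\le c(P_{a-1},P_a)+2D,\\
q&\ge P_{e+1}, & c(P_e,q)&\le c(P_e,P_{e+1})+2D.
\end{aligned}
\end{equation}
If the entering edge is the first edge of $P$, take $p=u$. Otherwise, let $(p,y_0)$ be its witness as a rise. Then $P_{a-1}\le p$ and $y_0\le P_a$, so~\eqref{eq:monge} gives
\[
c(P_{a-1},y_0)+c(p,P_a)\le c(P_{a-1},P_a)+c(p,y_0).
\]
Costs are nonnegative and the witness is cheap, which proves the first line of~\eqref{eq:anchors}. If the leaving edge is the last edge of $P$, take $q=v$. Otherwise, let $(x_0,q)$ be its witness as a drop. Then $x_0\le P_e$ and $P_{e+1}\le q$, and the second line follows in the same way.

Consider the functions~\eqref{eq:phi} for $X,p,q$. The path $(p,P_a,\dots,P_e,q)$ shows that $\phi(P_a)\le c(P)+4D\le6D$. Let $y^*$ be the lowest vertex of $X_a$ with $\tilde\phi(y^*)=\tilde\phi(P_a)$. It is a landmark, and $y^*\le P_a$. By Observation~\ref{obs:estimate},
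\[
\tilde\phi(y^*)=\tilde\phi(P_a)\le\phi(P_a)+2\eta<8D-\eta.
\]
The same observation therefore applies to both terms of $\tilde\phi(y^*)$, and gives $\phi(y^*)\le\phi(P_a)+4\eta$.

Let $Q$ be a path from $p$ to $q$ through $X$ that visits $y^*$ and has cost $\phi(y^*)$. Let $P'=(P_{a-1},\dots,P_{e+1})$. By~\eqref{eq:anchors}, the path $P'\vee Q$ goes from $p$ to $q$ through $X$. It visits $P_a$, so its cost is at least $\phi(P_a)$. Observation~\ref{obs:uncross} yields
\[
c(P'\wedge Q)\le c(P')+\phi(y^*)-\phi(P_a)\le c(P')+4\eta.
\]
The path $P'\wedge Q$ has the same ends as $P'$, goes through $X$, and visits $y^*$. Substituting it for $P'$ is the required rerouting.

After all turns have been treated, cut $P$ at the first vertex of each turn. The first subpath is a single edge. Every other subpath, without its last vertex, consists of one turn followed by zero or more stretches that are not turns. The marked edges between these stretches all carry the same single mark. Hence this portion of the original path had no drop or had no rise, and so it lay in one track. Blocks have been preserved, so the subpath goes through one piece.
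\end{proof}

\begin{lemma}\label{lem:thin}
Given the estimates $T_X$, we can report with $O(\log(NM))$ bits a region $S\subseteq R$ of width at most $M^{25}$ such that
\[
[d_S(u,v)]_D\le[d_R(u,v)]_D+8m\eta.
\]
\end{lemma}
\begin{proof}
For every piece $X$ and every pair of landmarks $(z,z')$ of positive span, construct a \emph{greedy path} from $z$ to $z'$ as follows. If the current vertex $x$ is in the layer preceding $z'$, move to $z'$. Otherwise, move to the lowest vertex $y$ of $X$ in the next layer that minimizes $T_X(x,y)+T_X(y,z')$. We skip the triple $X,z,z'$ if $X$ misses an intermediate layer.

Let $S$ consist of the landmarks other than $u,v$ and the inner vertices of all greedy paths. Then $S\subseteq R$, and its width is at most $M^{10}+M^4M^{20}\le M^{25}$. Landmarks are found by a constant number of nested loops, and a greedy path is traced keeping only its current vertex. The space bound follows from Observations~\ref{obs:compose} and~\ref{obs:pieces}.

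The inequality is trivial if $d_R(u,v)>D$. Otherwise, take the path of Lemma~\ref{lem:key}. Consider one of its subpaths, from $z$ to $z'$ through $X$. We have $d_X(z,z')\le2D$. Suppose that the corresponding greedy path is at a vertex $x$ with $d_X(x,z')\le3D$ and chooses $y$. The minimized sum is at most $d_X(x,z')+2\eta<8D-\eta$, so by Observation~\ref{obs:estimate},
\[
c(x,y)+d_X(y,z')\le d_X(x,z')+4\eta.
\]
By induction, the remaining distance never exceeds $2D+4m\eta\le3D$, and the greedy path loses at most $4\eta$ per edge. Replacing every subpath by its greedy path gives a path through $S$ of cost at most $d_R(u,v)+8m\eta$.
\end{proof}

\section{Refining an estimate}\label{sec:refine}

We now state the task that our recursion solves. Let $2\le m\le N$, $E\ge2$ and $E^{10}\le N$. An \emph{$(m,N,E)$-solver} receives $(1,E^{10})$-estimates of the edge costs of a Monge graph of length at most $m$ and width at most $N$. It also receives a vertex $u$ of the first layer and a vertex $v$ of the last. It returns an $(E,E^9)$-estimate of $d(u,v)$.

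\begin{observation}\label{obs:base}
There is a $(2,N,E)$-solver that uses $O(\log N)$ bits.
\end{observation}

This solver tries each of the at most $N$ paths, adds the estimates of its edges, and truncates the smallest sum at $E^9$. Its error is at most $2$.

We return to the setting of Section~\ref{sec:structure}. The next lemma improves a coarse estimate for $R$ using fine estimates for narrower regions and for shorter spans.

\begin{lemma}\label{lem:refine}
Let $b,F,g,\eta$ be positive integers with $2\le b\le m$, $F\ge16m$ and $F^{11}D\le M$. Suppose that we have a $(b,M^{25},F)$-solver that uses $s$ bits, and that we are given
\begin{enumerate}
\item[(i)] $(\eta,F^{11}D)$-estimates of $d_X$ for every piece $X$ and all pairs of span at most $b^g$;
\item[(ii)] $(\eta,F^{11}D)$-estimates of $d_R$ for all pairs of span at most $b^{g-1}$;
\item[(iii)] $(F^4\eta,D)$-estimates of $d_R$ for all pairs of span at most $b^g$.
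\end{enumerate}
Then we can report $(F^2\eta,D)$-estimates of $d_R$ for all pairs of span at most $b^g$, using $O(s+\log(NM))$ bits.
\end{lemma}
\begin{proof}
If $F^2\eta\ge D$, then $0$ is a valid answer for every pair. So assume that $F^2\eta<D$, which implies $4m\eta\le D$. We treat the pairs $(u,v)\in V_i\times V_j$ one at a time.

Truncate the estimates (i) at $8D$, and let $S$ be the region of Lemma~\ref{lem:thin}. Choose indices $i=i_0<i_1<\dots<i_\ell=j$, with $\ell\le b$ and consecutive differences at most $b^{g-1}$. Form the graph with layers
\[
\{u\},\ S_{i_1},\ \dots,\ S_{i_{\ell-1}},\ \{v\}
\]
and edge costs $d_R(x,y)$. By Observation~\ref{obs:uncross} it is a Monge graph, of length at most $b$ and width at most $M^{25}$. Since $S\subseteq R$, its distance $d^*$ from $u$ to $v$ lies between $d_R(u,v)$ and $d_S(u,v)$. Hence
\begin{equation}\label{eq:sandwich}
[d_R(u,v)]_D\le[d^*]_D\le[d_R(u,v)]_D+8m\eta.
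\end{equation}

Next we make the numbers small. Let $\pi(x)$ be the estimate of $d_R(u,x)$ given in (iii), with $\pi(u)=d_R(u,u)=0$. Put $\sigma=2F^4\eta$, and give the edges of the small graph the new costs
\[
c'(x,y)=\frac{d_R(x,y)+\pi(x)-\pi(y)+\sigma}{2\eta}.
\]
These costs still satisfy~\eqref{eq:monge}. Since $x=u$ or $x\in R$, we have $[d_R(u,y)]_D\le[d_R(u,x)]_D+d_R(x,y)$. Therefore $\pi(y)\le\pi(x)+d_R(x,y)+\sigma$, and $c'$ is nonnegative.

To estimate $c'(x,y)$, replace $d_R(x,y)$ by its estimate from (ii), round to the nearest integer, and clip to $[0,F^{10}]$. If $d_R(x,y)\le F^{11}D$, the replacement and the rounding each cause an error of at most $1/2$. Otherwise, both $c'(x,y)$ and the value before rounding are at least $(F^{11}D-\eta-D)/(2\eta)\ge F^{10}$. In both cases we obtain a $(1,F^{10})$-estimate, so the solver applies.

The distance from $u$ to $v$ under $c'$ is $(d^*-\pi(v)+\ell\sigma)/(2\eta)$. The solver returns an $(F,F^9)$-estimate $w$ of this number. Thus $2\eta w+\pi(v)-\ell\sigma$ is within $2F\eta$ of $\min(d^*,\theta)$, where
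\[
\theta=2\eta F^9+\pi(v)-\ell\sigma\ \ge\ [d_R(u,v)]_D+\eta\,(2F^9-F^4-2bF^4)\ \ge\ [d_R(u,v)]_D.
\]
We report $2\eta w+\pi(v)-\ell\sigma$, clipped to $[0,D]$. This integer is within $2F\eta$ of $\min(d^*,\theta,D)$. By~\eqref{eq:sandwich} and the bound on $\theta$, that minimum is within $8m\eta$ of $[d_R(u,v)]_D$. The total error is at most $(2F+8m)\eta\le F^2\eta$.

The input of the solver is generated with $O(\log(NM))$ bits, with the vertices of each layer renumbered consecutively in their order. Observation~\ref{obs:compose} gives the space bound.
\end{proof}

\section{A divide-and-conquer approach}\label{sec:dc}

Lemma~\ref{lem:refine} suggests a recursion on the width and on the span. Its depth will be $O(r)$, and each node will need $O(r)$ refinements. Finishing the children of a node before refining the node itself would compose $O(r^2)$ procedures, which is too many. However, a refinement only needs the children to be slightly more accurate than their parent. We therefore refine all nodes together, and $O(r)$ rounds suffice.

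\subsection{From a small solver to a large one}

\begin{theorem}\label{thm:step}
Let $r,b\ge2$, $F\ge16b^r$, $E=F^{300r}$ and $M\ge E^{10}$ be integers. From a $(b,M^{25},F)$-solver that uses $s$ bits we obtain a $(b^r,M^{25r},E)$-solver that uses $O(r(s+r\log M))$ bits. The hidden constant is absolute.
\end{theorem}
\begin{proof}
Put $m=b^r$, $N=M^{25r}$ and $K=E^{10}=F^{3000r}$. The input consists of $(1,K)$-estimates of the edge costs. For $0\le t\le26r$ and $\tau\ge0$, define the integers
\[
D_t=K/F^{11t},\qquad \eta(t,\tau)=F^{2\max(t+1,\ 1500r+2t-\tau)}.
\]
Note that $D_t\ge K/F^{286r}\ge E^9$.

We define a tree whose nodes are triples $(R,h,g)$, where $R$ is a region of width at most $M^h$. The \emph{rank} of such a node is $t=h+g$. The root is $(V,25r,r)$, where $V$ is the set of all vertices. A node is a leaf if $h=0$ or $g=0$.

At any other node, call an edge cheap if its input estimate is at most $D_t+1$. Every edge of cost at most $D_t$ is then cheap. Since $D_t+2<K$, a cheap edge costs at most $D_t+2\le2D_t$. Moreover, $F^{11}D_t\le K\le M$ and $F\ge16m$, so the assumptions of Section~\ref{sec:structure} hold with $D=D_t$. The children of the node are $(R,h,g-1)$ and the triples $(X,h-1,g)$ for all pieces $X$ of $R$. They all have rank $t-1$.

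Each node has a \emph{table} that contains an estimate of $d_R(x,y)$ for every pair of span at most $b^g$. Algorithm~\ref{alg:solver} describes how the tables evolve. Neither the tree nor the tables are stored; they are passed from one step to the next by Observation~\ref{obs:compose}.

\begin{algorithm}[ht]
\caption{Estimating $d(u,v)$ with the help of a smaller solver}
\label{alg:solver}
\begin{algorithmic}[1]
\STATE Generate the tree, one level at a time
\STATE Fill the tables of the leaves directly, and fill all other tables with zeros
\FOR{$\tau=1$ to $1526r$}
\STATE For every inner node, of rank $t$, obtain a new table from the tables of round $\tau-1$, using Lemma~\ref{lem:refine} with $D=D_t$ and $\eta=\eta(t-1,\tau-1)$
\ENDFOR
\STATE Report the entry of the root for $(u,v)$, truncated at $E^9$
\end{algorithmic}
\end{algorithm}

We claim that after round $\tau$, the table of a node of rank $t$ consists of $(\eta(t,\tau),D_t)$-estimates.

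At a leaf, each relevant pair is joined by at most one path through $R$. We add the input estimates of its edges and truncate at $D_t$. If there is no path, we enter $D_t$. The error is at most $m\le\eta(t,\tau)$ for every $\tau$.

At an inner node, the claim holds for $\tau=0$ because $\eta(t,0)\ge K$. For $\tau\ge1$, let $\eta=\eta(t-1,\tau-1)$. The definitions give
\[
D_{t-1}=F^{11}D_t,\qquad \eta(t,\tau-1)\le F^4\eta,\qquad \eta(t,\tau)=F^2\eta.
\]
By induction, the previous tables of the children supply (i) and (ii) of Lemma~\ref{lem:refine}, and the previous table of the node supplies (iii). The lemma then proves the claim.

The root has rank $26r$, so its final error is at most $\eta(26r,1526r)=F^{52r+2}\le E$. Since $D_{26r}\ge E^9$, the output is an $(E,E^9)$-estimate of $d(u,v)$.

It remains to bound the space. The tree has depth at most $26r$, and a node has at most $M^4+1$ children. Hence the tree and all its tables have total size $N^{O(1)}$, and every number involved has $O(\log N)$ bits. By Observation~\ref{obs:pieces}, each level of the tree is generated from the previous one with $O(\log N)$ bits. By Lemma~\ref{lem:refine}, each round uses $O(s+\log N)$ bits, since the nodes are processed one after another. We compose $O(r)$ such procedures, and $\log N=25r\log M$.
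\end{proof}

\subsection{The full recursion}

\begin{theorem}\label{thm:main}
Let $L\ge4$ be an integer, and consider a Monge graph whose length, width and finite costs are at most $2^L$. Suppose that, using $O(L+p)$ bits, we can decide whether a given edge has finite cost and, if so, compute that cost within $2^{-p}$. Then a deterministic algorithm with
\[
L\cdot2^{O(\sqrt{\log L})}
\]
bits of workspace decides whether $d(u,v)$ is finite. If it is, the algorithm computes $d(u,v)$ within $2^{-L}$ and reports a path of cost at most $d(u,v)+2^{-L}$. For integer costs, it thus finds the exact distance and a shortest path.
\end{theorem}
\begin{proof}
Logarithms are binary. Let $k=\lceil\sqrt{\log(4L)}\,\rceil$ and $r=2^k$, so that $4L\le r^k\le L\cdot2^{O(k)}$. For $0\le i\le k$, define $m_i$, $E_i$ and $M_i$ by
\[
\log m_i=r^i,\qquad \log E_i=(r+4)(300r)^i,\qquad \log M_i=\mu r^i,\qquad\text{where }\mu=10r(r+4)300^k.
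\]
For $i<k$ we have
\[
m_{i+1}=m_i^r,\quad M_{i+1}=M_i^r,\quad E_{i+1}=E_i^{300r},\quad E_i\ge16m_i^r,\quad M_i\ge E_{i+1}^{10}.
\]
Observation~\ref{obs:base} gives an $(m_0,M_0^{25},E_0)$-solver with $s_0=O(\mu)$ bits. Theorem~\ref{thm:step} turns an $(m_i,M_i^{25},E_i)$-solver with $s_i$ bits into an $(m_{i+1},M_{i+1}^{25},E_{i+1})$-solver with
\[
s_{i+1}\le Cr\,(s_i+\mu r^{i+1})
\]
bits, for an absolute constant $C$. All these solvers are one recursive program, with $k$ and $i$ as parameters. Dividing by $r^{i+1}$ gives $s_{i+1}/r^{i+1}\le C(s_i/r^i+\mu r)$. Since $\mu r=2^{O(k)}$, we conclude that
\[
s_k\le r^k\,2^{O(k)}=L\cdot2^{O(\sqrt{\log L})}.
\]

The last solver accepts graphs of length and width $2^L$. Let $E=E_k$, and note that $4L\le\log E\le L\cdot2^{O(k)}$. Discard the layers before $u$ and after $v$, and multiply all costs by $2^{3L}E$. By assumption, $(1,E^{10})$-estimates of the scaled costs can be computed with $O(\log E)$ bits. A finite scaled distance is at most $2^{5L}E\le E^3<E^9-2E$. Hence the answer of the solver tells us whether $d(u,v)$ is finite, and if so determines it within $2^{-3L}$.

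To report a path, start at $u$. From the current vertex $x$, move to a vertex $y$ of the next layer that minimizes the sum of the computed values of $d(x,y)$ and $d(y,v)$; the last step goes to $v$. Each step loses at most $4\cdot2^{-3L}$, so the total loss is at most $2^{2-2L}\le2^{-L}$. Only $O(L)$ further bits are needed.
\end{proof}

\subsection{Plane graphs, sequences and polygons}

It remains to express the problems of the introduction as Monge graphs. In each case $L=O(\log n)$, and the reduction uses $O(\log n)$ bits apart from the evaluation of square roots. A Euclidean length can be computed within $2^{-p}$ by binary search with $O(\log n+p)$ bits, as Theorem~\ref{thm:main} requires.

Consider first a plane straight-line graph whose edges point strictly from left to right. Draw a vertical line through every vertex. The points in which the drawing meets one such line, ordered from bottom to top, form a layer. The lines cut the edges into segments. Assign the weight of each edge to its leftmost segment and weight zero to its other segments. Pairs of points not joined by a segment cost $\infty$.

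If $x<x'$ and $y<y'$, then the segments $xy'$ and $x'y$ would cross. So at least one of them is absent, and~\eqref{eq:monge} holds. All paths between two given vertices have the same number of segments. We can therefore remove negative weights by adding one large number to every segment.

For two sequences, take the usual alignment graph. It has edges from $(i,j)$ to $(i+1,j)$, $(i,j+1)$ and $(i+1,j+1)$. Placing $(i,j)$ at the point $(i+j,j-i)$ gives a drawing of the above kind. For edit distance, the three edges carry the costs of a deletion, an insertion, and a substitution or match. For a longest common subsequence, diagonal edges of matching symbols have weight $-1$ and all others have weight $0$. For dynamic time warping, an edge entering $(i,j)$ has as its weight the distance between the $i$-th vertex of one chain and the $j$-th vertex of the other, and we add the distance between the two first vertices at the end.

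Finally, let $\Poly$ be a closed polygon with holes and let $u,v\in\Poly$. Treat $u$ and $v$ as vertices, and assume that no two vertices have the same $x$-coordinate. A shortest monotone path bends only at vertices: any other point has a convex neighborhood in $\Poly$, and replacing a subpath by a chord preserves monotonicity. Take all segments in $\Poly$ that join two vertices and contain no third one. Direct them from left to right, subdivide them at their crossings, and weight each part by its length. The result is a plane graph of polynomial size with rational coordinates of $O(\log n)$ bits. Its directed paths are monotone paths in $\Poly$, and they include a shortest one whenever a monotone path exists.

In this way we can generate the symmetric matrix of monotone distances between all pairs of vertices of $\Poly$, with a zero diagonal. Suppose that some geodesic from $u$ to $v$ consists of at most $k\le n$ parts, each monotone in one direction or the other. Its length is then an entry of the matrix obtained by $\lceil\log k\rceil$ squarings in the $(\min,+)$ sense. Each squaring adds $O(\log n)$ bits and at most doubles the error.

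The following theorem collects these consequences.

\begin{theorem}\label{thm:summary}
Let the input have size $n$, with integer coordinates and weights of $O(\log n)$ bits, and let $a$ be a constant. Each of the following can be computed deterministically with $2^{O(\sqrt{\log\log n})}$ variables:
\begin{itemize}
\item[-] an exact shortest or longest path between two vertices of a plane straight-line graph whose edges point strictly from left to right;
\item[-] the weighted edit distance, an optimal alignment, and a longest common subsequence of two strings;
\item[-] the dynamic time warping distance of two polygonal chains, within $n^{-a}$;
\item[-] a monotone path between two points of a polygon with holes in general position, if one exists, whose length is within $n^{-a}$ of the minimum.
\end{itemize}
Given a bound $k$ on the number of monotone parts of some geodesic between the two points, $O(\log k)$ further variables suffice to compute their geodesic distance within $n^{-a}$.
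\end{theorem}

\end{document}
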